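# Sharp stability of the logarithmic Brunn–Minkowski inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that two centered convex bodies in $\mathbb R^n$ are within $\delta$ of equality in the logarithmic Brunn–Minkowski or logarithmic Minkowski inequality. We prove that, in relative volume, they are within $C_n\delta^{1/4}$ of an equality pair and within $C_n\delta^{1/2}$ of being linear images of each other. Both exponents are optimal in every dimension. No symmetry, smoothness or a priori closeness is assumed. We also show that the optimal constant in the quantitative Brunn–Minkowski inequality for convex bodies has order $n^{-2}$.

## 1. Introduction

A convex body $K\subset\mathbb R^n$, $n\ge2$, is *centered* if its centroid is the origin. Write $|K|$ for its volume, $h_K$ for its support function, and $d\bar V_K=h_K\,dS_K/(n|K|)$ for its normalized cone-volume measure. For a positive function $g$ on the sphere, let $W[g]=\{x:u\cdot x\le g(u)\text{ for all }u\}$. Put $K_t=W[h_K^{1-t}h_L^t]$. The logarithmic Brunn–Minkowski and Minkowski inequalities are
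$$
|K_\lambda|\ge|K|^{1-\lambda}|L|^\lambda,\qquad n\int\log\frac{h_L}{h_K}\,d\bar V_K\ge\log\frac{|L|}{|K|}.\tag{1}
$$

Böröczky, Lutwak, Yang and Zhang [BLYZ] conjectured (1) for origin-symmetric bodies and proved it in the plane. Saroglou [Sa] treated unconditional bodies, and Böröczky and Kalantzopoulos [BK] treated bodies with $n$ independent reflection symmetries. In 2026 an OpenAI preprint [O] proved the origin-symmetric conjecture. Liu, Sun and Xiong [LSX] then proved (1) for all centered bodies. They showed that equality holds exactly for the *equality pairs*
$$
K=Z_1\oplus\dots\oplus Z_r,\qquad L=\theta_1Z_1\oplus\dots\oplus\theta_rZ_r,
$$
where $r\ge1$, $\theta_j>0$, and the $Z_j$ are centered bodies in complementary subspaces.

Stability has been known only in special classes. Under the reflection symmetries of [BK], Böröczky and De [BD1] proved closeness to an equality pair up to a dilation factor $1+c^n\delta^{1/(95n)}$. They treated the corresponding Minkowski problem in [BD2]. Ding, Gao and Li [DGL] obtained stability results for $L_p$ inequalities under a local $C^2$ assumption. We settle the general case with optimal exponents.

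Say that a centered pair $(K,L)$ has *deficit at most $\delta$* if either
$$
\log\frac{|K_\lambda|}{|K|^{1-\lambda}|L|^\lambda}\le\delta\min(\lambda,1-\lambda)\quad\text{for some }\lambda\in(0,1),
$$
or
$$
n\int\log\frac{h_L}{h_K}\,d\bar V_K\le\log\frac{|L|}{|K|}+\delta .
$$
Let $\alpha(K,L)$ be the volume of the symmetric difference of the dilates of $K$ and $L$ that have volume one. Let $\operatorname{dec}(K)$ be the infimum of $|Z|/|K|-1$ over convex bodies $Z\supset K$ that are nontrivial direct sums.

**Theorem 1.** *There is $C=C(n)$ such that every centered pair $(K,L)$ with deficit at most $\delta>0$ has the following properties.*

*(i) There are $T\in GL(n)$ and a convex body $K'$ such that $K\subset K'$, $L\subset TK'$, and*
$$|K'|\le(1+C\delta^{1/2})|K|,\qquad|TK'|\le(1+C\delta^{1/2})|L|.$$

*(ii) There is an equality pair $(K^*,L^*)$ such that $K\subset K^*$, $L\subset L^*$, and*
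$$|K^*|\le(1+C\delta^{1/4})|K|,\qquad|L^*|\le(1+C\delta^{1/4})|L|.$$

*(iii) $\operatorname{dec}(K)\,\alpha(K,L)\le C\delta^{1/2}$.*

*None of these exponents can be increased in any dimension $n\ge2$. For $n\ge3$ they cannot be increased even for origin-symmetric bodies.*

Theorem 1 also gives Hölder stability of the centered, and hence of the even, logarithmic Minkowski problem. Suppose that $K$ and $L$ are centered and lie between the balls of radii $1$ and $R$ about the origin. The two logarithmic Minkowski deficits sum to $n\int\log(h_L/h_K)\,d(\bar V_K-\bar V_L)$, and the integrand is $2R$-Lipschitz. So Theorem 1 applies with $\delta=2nR\,W_1(\bar V_K,\bar V_L)$, where $W_1$ is the Wasserstein distance.

Our second result concerns the classical inequality.

**Theorem 2.** *If $K,L\subset\mathbb R^n$ are centered convex bodies of volume one and $0<\lambda<1$, then*
$$
|(1-\lambda)K+\lambda L|^{1/n}\ge1+\frac{\min(\lambda,1-\lambda)}{54\,n^2}\,|K\triangle L|^2 .
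$$
*The order $n^{-2}$ is optimal.*

Figalli, Maggi and Pratelli [FMP] proved an estimate of this form. Segal [Se] improved the constant to order $n^{-7}$, and Kolesnikov and Milman [KM] to $n^{-5}$ up to a power of the Kannan–Lovász–Simonovits constant. Harutyunyan [H] conjectured the order $n^{-2}$, which Segal had shown to follow from Dar's conjecture [D]. Theorem 2 turns out to be a short consequence of (1). We do not prove Dar's conjecture, and we do not optimize $C(n)$ in Theorem 1.

**Method.** The proof of (1) in [O, LSX] rests on a tensor identity for the moment map. Its remainder controls a matrix field inside the body, and [LSX] use this to find the equality cases. That control degenerates at the boundary, where a sharp volume estimate is decided. We prove boundary estimates for the moment map that are uniform over all polytopes. They show that facet normals are approximate eigenvectors of one matrix (Proposition 4). A transfer lemma for cone-volume measures (Lemma 3) then makes this local statement global, however different the positions of $K$ and $L$ are.

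## 2. Conventions and cited results

Constants $C,c$, and those implicit in $\lesssim$ and $\asymp$, depend only on $n$. The unit ball is $\mathbb B$. A body $Q$ is *round* if $\mathbb B\subset Q\subset C\mathbb B$. Measures on the sphere are regarded as measures on rays of normal vectors, so they transform naturally under $GL(n)$. For standard convexity facts see [Sch].

For a convex body $Q$ with the origin in its interior, put
$$\mathcal P(Q)=\min_{\xi\in\mathbb R^n}\log\int_Qe^{-\xi\cdot x}dx .$$
Let $\xi_Q$ be the minimizer. Let $\omega_Q$ be the image, under the Gauss map $\nu$, of the probability measure on $\partial Q$ proportional to $(x\cdot\nu)e^{-\xi_Q\cdot x}d\mathcal H^{n-1}$.

**(F1)** [LSX, Sections 2 and 3]. The functional $\mathcal P$ is continuous and increasing, and $\mathcal P(Q)\le\log|Q|$. For centered $Q$ we have $\mathcal P(Q)=\log|Q|$ and $\omega_Q=\bar V_Q$. The map $a\mapsto\mathcal P(W[e^a])$ is concave on $C(S^{n-1})$, with derivative $n\omega_Q$ at $\log h_Q$. In particular,
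$$
\mathcal D(Q,R):=n\int\log\frac{h_R}{h_Q}\,d\omega_Q-\mathcal P(R)+\mathcal P(Q)\ge0 .
$$

If $Q$ is round, then $|\xi_Q|\lesssim1$, because $\int_{\mathbb B}e^{-\xi_Q\cdot x}dx\le|Q|$. Hence $\omega_Q\asymp S_Q$.

**(F2)** [LSX, Lemmas 3.1 and 3.2], building on [BB, CK, Kl, O]. Let $\mu=e^{-V}dx$ be a probability measure with mean zero, where $V\in C^\infty(\mathbb R^n)$ and $D^2V\ge\varepsilon I$ for some $\varepsilon>0$. There is a smooth convex $\varphi$ such that $z\mapsto x=\nabla\varphi(z)$ is a diffeomorphism of $\mathbb R^n$ carrying $e^{-\varphi}dz$ to $\mu$. The matrix $\tau=D^2\varphi(z)$, regarded as a function of $x$, is positive definite and bounded. Define $\partial^*Y=\nabla V\cdot Y-\operatorname{div}Y$, acting rowwise on matrices. Then $\partial^*\tau=x$, and the functions
$$\partial^*\partial^*(\tau\,D^2v\,\tau),\qquad v\in C_c^\infty(\mathbb R^n),$$
form a dense subspace of the orthogonal complement of the affine functions in $L^2(\mu)$.

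## 3. A transfer lemma

**Lemma 3.** *Let $R$ be round and let $Q$ contain the origin in its interior. If $\chi:S^{n-1}\to[-1,1]$ is $1$-Lipschitz, then*
$$\Big|\int\chi\,d(\omega_R-\omega_Q)\Big|\lesssim\mathcal D(Q,R)^{1/2}.$$

*Proof.* Extend $\chi$ to be $0$-homogeneous and put $R_s=W[h_Re^{s\chi}]$. We claim that for $|s|\le c$,
$$
\mathcal P(R_s)\ge\mathcal P(R)+ns\int\chi\,d\omega_R-Cs^2.\tag{2}
$$
Let $N,N_s$ be the gauges of $R,R_s$, so that $N_s(x)=\max_{y\in\partial R^\circ}e^{-s\chi(y)}y\cdot x$. Suppose that $1\le|x|\le2$ and that $y_0=\nabla N(x)$ exists. Then
$$
\begin{aligned}
e^{s\chi(y_0)}N_s(x)&\le\max_{y\in R^\circ}\big(y\cdot x+C|s||y-y_0|\big)=\max_{|v|\le C|s|}\big(N(x+v)-y_0\cdot v\big)\\
&\le N(x)+\sum_{k=1}^n\big[N(x+C'se_k)+N(x-C'se_k)-2N(x)\big].
\end{aligned}
$$
The last step bounds the nonnegative convex function $v\mapsto N(x+v)-N(x)-y_0\cdot v$ by the sum of its values at the vertices of a cross-polytope. Since $N$ is convex and $1$-Lipschitz, each second difference has integral $O(s^2)$ over $[-2,2]^n$.

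Therefore the radial functions satisfy $\rho_{R_s}\ge(1+s\chi(\nabla N))\rho_R-\epsilon_s$, where $\epsilon_s\ge0$ and $\int_{S^{n-1}}\epsilon_s\lesssim s^2$. Also $|\rho_{R_s}-\rho_R|\lesssim|s|$. For $|\xi|\le C$, polar coordinates now give
$$
\log\int_{R_s}e^{-\xi\cdot x}\ge\log\int_Re^{-\xi\cdot x}+s\,\frac{\int_{\partial R}\chi(\nu)(x\cdot\nu)e^{-\xi\cdot x}}{\int_Re^{-\xi\cdot x}}-Cs^2 .
$$
The first term on the right is at least $\mathcal P(R)+c|\xi-\xi_R|^2$. The quotient is within $C|\xi-\xi_R|$ of $n\int\chi\,d\omega_R$. Taking $\xi=\xi_{R_s}$ proves (2).

On the other hand, $\mathcal D(Q,R_s)\ge0$ gives $\mathcal P(R_s)\le\mathcal P(R)+\mathcal D(Q,R)+ns\int\chi\,d\omega_Q$. Combine this with (2) at $s=\pm\mathcal D(Q,R)^{1/2}$, or let $s\to0$ if $\mathcal D(Q,R)=0$. If $\mathcal D(Q,R)^{1/2}>c$, the lemma is trivial. ∎

## 4. Reduction to polytopes

Fix $(K,L)$ as in Theorem 1. Centered bodies satisfy $-K\subset nK$. By John's theorem we may choose coordinates and $A=\operatorname{diag}(a_1,\dots,a_n)$ such that $K$ and $e^{-A}L$ are round. If $\delta\ge1$, the conclusions hold with $K'=K^*=[-C,C]^n$, $T=e^A$ and $L^*=TK^*$. So assume $\delta<1$. Put
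$$
f=\log\frac{h_L}{h_K},\qquad g_t=h_Ke^{tf},\qquad p_0(t)=(1-t)\log|K|+t\log|L| .
$$
Either deficit hypothesis implies $\mathcal P(K_{1/2})\le p_0(1/2)+\delta/2$. In the first case this follows from the concavity of $t\mapsto\mathcal P(K_t)$, and in the second from $\mathcal D(K,K_{1/2})\ge0$.

For a finite symmetric set $\Omega\subset S^{n-1}$, let
$$P_t=\{x:u\cdot x\le g_t(u)\text{ for }u\in\Omega\},\qquad p(t)=\mathcal P(P_t),\qquad\omega_t=\omega_{P_t}.$$
Fix $\Omega$ so dense that the $P_t$ are bounded and $p(1/2)\le p_0(1/2)+\delta$. By (F1), $p-p_0$ is concave and nonnegative, so
$$
0\le p-p_0\le2\delta\quad\text{on }[0,1].\tag{3}
$$

*The polytopes $e^{-tA}P_t$ are round.* Indeed, Hölder's inequality gives $|e^{tA}u|\le|u|^{1-t}|e^Au|^t\le g_t(u)$, so they contain $\mathbb B$. Also $-P_t\subset nP_t$, so $p(t)\ge\log|P_t\cap-P_t|\ge\log|P_t|-n\log n$. By (3) they have bounded volume, and hence bounded diameter.

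Define
$$
y_t(u)=\frac{e^{tA}u}{g_t(u)}=e^{t(A-f(u))}y_0(u).
$$
Then $e^{-tA}P_t=\{x:y_t(u)\cdot x\le1,\ u\in\Omega\}$. We have $|y_t|\le1$ everywhere, and $|y_t|\ge c$ on $\operatorname{supp}\omega_t$.

**Proposition 4.** *For every interval $I\subset[0,1]$ of positive length there are $t\in I$ and a matrix $M$ such that*
$$\int|My_t-fy_t|\,d\omega_t\lesssim\frac{\sqrt\delta}{|I|}.$$

## 5. Proof of Proposition 4

Put $\gamma=\sqrt\delta/|I|$. We use a parameter $q\to\infty$. The terms $o(1)$ and $O(1)$, and the meaning of "large $q$", may depend on $K,L,\Omega,I,\delta$. The constants in $\lesssim$ still depend only on $n$.

### 5.1. Smoothing

Let
$$
F_q(t)=\min_\xi\log\int\exp\Big(-\frac{|x|^2}q-\xi\cdot x-\sum_{u\in\Omega}e^{q(u\cdot x-g_t(u))}\Big)dx .
$$
If $t_q\to t$, the integrals converge to $\int_{P_t}e^{-\xi\cdot x}dx$ locally uniformly in $\xi$, by dominated convergence. By convexity in $\xi$, the minimizers converge too, and $F_q\to p$. Apply the mean value theorem to the second difference of $F_q$ over $I$. By (3), there is $t_q\in I$ with
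$$-F_q''(t_q)\le16\gamma^2+o(1).\tag{4}$$
Pass to a subsequence along which $t_q$ converges.

Change variables by $e^{-t_qA}$ and enumerate $\Omega=\{u_i\}$. Write
$$
P=e^{-t_qA}P_{t_q},\qquad y_i=y_{t_q}(u_i),\qquad f_i=f(u_i),\qquad k_i=q\,g_{t_q}(u_i),
$$
and put $\ell_i=1-y_i\cdot x$ and $\beta_i=e^{-k_i\ell_i}$. The normalized minimizing density is a mean-zero probability measure $\mu=e^{-V}dx$ with $V=V_0+\sum\beta_i$. Here $V_0$ is a strictly convex quadratic polynomial whose coefficients are $\lesssim1$ for large $q$. Write $\mathbb E$ for integration against $\mu$. We have
$$
\mathbb E\,\beta_i(1+k_i|\ell_i|)=o(1),\qquad k_i\,\mathbb E\beta_i=O(1).\tag{5}
$$
The first bound is dominated convergence. The second follows from the first and $\mathbb E\,x\cdot\nabla V=n$.

Differentiating twice in $t$ gives
$$
F_q''(t_q)=\mathbb E(G^\perp)^2-\sum_i(k_i^2-k_i)f_i^2\,\mathbb E\beta_i,\qquad G=\sum_ik_if_i\beta_i.\tag{6}
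$$
Here $G^\perp$ is the component of $G$ orthogonal to the affine functions. Its linear component is removed by the minimization in $\xi$.

### 5.2. The interior remainder

Take $\varphi,\tau$ from (F2), translating $z$ so that $\nabla\varphi(0)=0$. Let $\psi$ be the Legendre transform of $\varphi$, so that $z=\nabla\psi(x)$ and $D^2\psi=\tau^{-1}$. We write $\|\cdot\|$ for tensor norms in the metric $D^2\psi$. Thus $\|e\|^2=D^2\psi(e,e)$ for a vector, and $\|y\|^2=\tau(y,y)$ for a covector. All derivatives are ordinary partial derivatives.

For $v\in C_c^\infty$, put $B=\tau D^2v$, $\sigma=B\tau$ and $W=\partial^*\sigma$. Since $\partial^*\tau=x$,
$$
W=Bx-R,\qquad R^i=\sum_{j,k}\tau^{jk}\partial_kB^i_j.\tag{7}
$$
The next lemma is a form of the tensor identity of [O], as used in [LSX]. We include a proof because we need this form of the remainder.

**Lemma 5.** *Let $\Gamma^2=\|DW-B\|^2+\|\nabla B\|^2$. Then $\operatorname{tr}(DW^2)=\|DW\|^2$, and*
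$$\mathbb E\|DW\|^2\ge\tfrac12\mathbb E\,\Gamma^2+\mathbb E\operatorname{tr}(D^2V\,B\tau B^{\mathsf T}).$$

*Proof.* At a given point, choose linear coordinates with $\tau=I$ and $B=\operatorname{diag}(b_i)$. The tensor $c_{ijk}=\partial_k\tau^{ij}=-\psi_{ijk}$ is symmetric, and
$$\partial_kB^i_j=v_{ijk}+b_jc_{ijk},\qquad\partial_k\sigma^{ij}=v_{ijk}+(b_i+b_j)c_{ijk}.$$
It follows that $R=\tau\nabla\operatorname{tr}B$. So $W=\tau\nabla(x\cdot\nabla v-v-\operatorname{tr}B)$ is a gradient in the variable $z$. Hence $DW\,\tau$ is symmetric, which is the first assertion.

For compactly supported vector fields, integration by parts gives
$$
\mathbb E\,\partial^*X\,\partial^*Y=\mathbb E\big[\operatorname{tr}(DX\,DY)+D^2V(X,Y)\big].\tag{8}
$$
Let $X_i$ be the $i$-th row of $\sigma$ and $Y_i$ the $i$-th column of $B$. Then $\mathbb E\operatorname{tr}(DW\,B)=\sum_i\mathbb E\,\partial^*X_i\,\partial^*Y_i$. Apply (8) first in the variable $x$. Then apply it in the variable $z$, where the potential is $\varphi$ and the two fields have components $(B^i_j)_j$ and $(v_{ij})_j$. Evaluating the invariant integrands in the coordinates above, we obtain
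$$
\begin{aligned}
\mathbb E\operatorname{tr}(DW\,B)&=\mathbb E\Big[\sum_{ijk}(v_{ijk}+(b_i+b_j)c_{ijk})(v_{ijk}+b_ic_{ijk})+\operatorname{tr}(D^2V\,B\tau B^{\mathsf T})\Big],\\
\mathbb E\operatorname{tr}(DW\,B)&=\mathbb E\Big[\sum_{ijk}(v_{ijk}+b_jc_{ijk})v_{ijk}+\|B\|^2\Big].
\end{aligned}
$$
For each triple $(i,j,k)$, write $J_l=v_{ijk}+b_lc_{ijk}$. By symmetry in the indices, the two triple sums add up to
$$
\sum_{ijk}(J_i^2+J_iJ_j)=\tfrac16\sum_{ijk}\big[(J_i+J_j+J_k)^2+J_i^2+J_j^2+J_k^2\big]\ge\tfrac12\|\nabla B\|^2 .
$$
Add the two identities and use $\|DW\|^2=\|DW-B\|^2+2\operatorname{tr}(DW\,B)-\|B\|^2$. ∎

By (F2), choose $v$ so that $\mathbb E(G^\perp)^2\le2\,\mathbb E\,\nabla G\cdot W-\mathbb E(\partial^*W)^2+o(1)$. Then (6) and (8) give
$$
-F_q''(t_q)+o(1)\ge\mathbb E\|DW\|^2+\sum_i\mathbb E\,\beta_i\big[k_i^2(y_i\cdot W-f_i)^2-k_if_i^2\big].\tag{9}
$$
We have $D^2V\ge\sum k_i^2\beta_i\,y_i\otimes y_i$. Also $\|B^{\mathsf T}y_i\|^2\ge2f_i\,\sigma(y_i,y_i)-f_i^2\,\tau(y_i,y_i)$, by expanding $\|B^{\mathsf T}y_i-f_iy_i\|^2\ge0$. Integration by parts yields
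$$
k_i^2\,\mathbb E\beta_i\sigma(y_i,y_i)=k_i\,\mathbb E\beta_i\,y_i\cdot W,\qquad k_i^2\,\mathbb E\beta_i\tau(y_i,y_i)=k_i\,\mathbb E\beta_i\,y_i\cdot x .
$$
So by Lemma 5, the right side of (9) is at least
$$
\tfrac12\mathbb E\Gamma^2+\sum_i\mathbb E\,\beta_i\big[k_i^2(y_i\cdot W-f_i)^2+2k_if_i(y_i\cdot W-f_i)+f_i^2k_i\ell_i\big].
$$
The middle term in the bracket is at least $-\frac12k_i^2(y_i\cdot W-f_i)^2-2f_i^2$. By (4) and (5), for large $q$,
$$
\mathbb E\Gamma^2\lesssim\gamma^2,\qquad\mathbb E\,\beta_i(y_i\cdot W-f_i)^2=O(q^{-2}),\qquad\mathbb E\|B\|^2=O(1).\tag{10}
$$
The last bound holds because (9) and (5) bound $\mathbb E\|DW\|^2$.

### 5.3. The moment map near the boundary

Let $d(x)=\min_i\ell_i(x)$. Put $d_q=\Lambda_0/q$, where $\Lambda_0$ is independent of $q$ and so large that $k_id_q\ge8$ and $\sum_ie^{-k_id_q/2}\le1$. Then the density of $\mu$ is $\gtrsim1$ on $\{d\ge d_q/2\}$. On each facet of $P$ fix an orthonormal tangent basis, and let $\sum_e$ denote summation over it.

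**Lemma 6.** *For large $q$ the following hold.*

*(a) $\tau(y_i,y_i)\le3\ell_i$ and $\tau\le CI$ on $\{d\ge d_q/2\}$.*

*(b) $|\nabla\psi|\lesssim\log(2/d)$ on $\{d\ge d_q\}$.*

*(c) $D^2\psi\le Cd^{-1}\log^3(2/d)\,I$ on $\{d\ge q^{-1/2}\}$.*

*(d) $\int_{\partial P}\sum_eD^2\psi(rx)(e,e)\,d\mathcal H^{n-1}(x)\lesssim\log\frac2{1-r}$ for $\frac12\le r\le1-d_q$.*

*Proof.* We use the $\mu$-symmetric operator $\mathcal L=\sum\tau^{ij}\partial_{ij}-x\cdot\nabla$ and the change-of-variables equation
$$\log\det D^2\varphi=V(\nabla\varphi)-\varphi.\tag{11}$$
In the variable $z$ we have $\mathcal L=\sum(\tau^{-1})_{ab}\partial_{z_a}\partial_{z_b}-\nabla V\cdot\nabla_z$. Indeed, the two operators have the same principal symbol, and by (11) both send $x_k$ to $-x_k$.

(a) Drop the index $i$, and put $m=\tau(y,y)=\varphi_{yy}$ and $s=k\ell$. Differentiating (11) twice, as in [Kl], gives
$$\mathcal Lm=\|D_z^2\varphi_y\|^2+D^2V(\tau y,\tau y)-m.$$
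Since $\|\nabla m\|^2\le m\|D_z^2\varphi_y\|^2$, it follows that $\mathcal L\log m\ge k^2e^{-s}m-1$.

Let $S(s)=\log(1+e^s)$, $\Sigma=1+S$ and $U=\log\big(km/(2\Sigma)\big)$. Then
$$
\mathcal LU\ge k^2m\big(e^{-s}-(\log\Sigma)''\big)-1-(k-s)\frac{S'}\Sigma .
$$
The inequalities $S''\le e^{-s}$ and $e^{-s}S\ge1-S'$ give
$$e^{-s}-(\log\Sigma)''\ge\frac{1-S'+S'^2}{\Sigma^2}\ge\frac3{4\Sigma^2}.$$
Since $S-sS'\le\log2$ and $k\ge4$, we also have $1+(k-s)S'/\Sigma\le(k+2)/\Sigma\le3k/(2\Sigma)$. Hence
$$\mathcal LU\ge\frac{3k}{2\Sigma}\,(e^U-1).$$
The function $U$ is bounded above, because $\tau$ is bounded. For a cutoff $\chi$, integration by parts gives $\mathbb E\,\chi^2U_+\mathcal LU\le\mathbb E\,U_+^2\|\nabla\chi\|^2$. The right side tends to zero as the cutoff is dilated. Thus $U\le0$, and so $m\le2\ell_++4/k$.

This proves the first bound in (a). The second follows because the convex hull of the $y_i$ is $P^\circ\supset c\mathbb B$.

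(b) The nonnegative functions $\bar\varphi=\varphi-\varphi(0)$ and $\bar\psi=\psi-\psi(0)$ satisfy $\bar\varphi(z)+\bar\psi(x)=x\cdot z$, which has expectation $n$. By convexity and the lower density bound, $\bar\psi\lesssim1$ on $\frac12\mathbb B$. Hence $\bar\varphi(z)\ge|z|/2-C$, and $\mathbb E|z|\lesssim1$. Borell's lemma for the log-concave measure $e^{-\varphi}dz$ gives $\mu(|\nabla\psi|\ge s)\le Ce^{-cs}$.

Fix $x$ with $d=d(x)\ge d_q$ and $z=\nabla\psi(x)\ne0$. Consider the ball of radius $d/8$ about $x+\frac d4\frac z{|z|}$. On this ball, monotonicity of $\nabla\psi$ gives $|\nabla\psi|\ge|z|/3$. The ball has measure $\gtrsim d^n$, which proves (b).

(c) Fix $x_0$ with $d_0=d(x_0)\ge q^{-1/2}$. On $E=\{d\ge d_0/2\}$ we have $|\nabla V|+|D^2V|\lesssim1$ and $|\nabla\psi|\le\Lambda:=C\log(2/d_0)$, where $\Lambda\ge1$. Put
$$w(x)=\frac{d_0}{25}-\big[\psi(x)-\psi(x_0)-\nabla\psi(x_0)\cdot(x-x_0)\big].$$
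If $x\in\partial E$, then $\ell_i(x)=d_0/2$ for some $i$, while $\ell_i(x_0)\ge d_0$. By (a), $D^2\psi\ge y_i\otimes y_i/(3\ell_i)$ on $E$. So the bracket is at least
$$\int_{d_0/2}^{d_0}\frac{\ell-d_0/2}{3\ell}\,d\ell\ge\frac{d_0}{24}.$$
Thus the convex set $\{w\ge0\}$ lies in the interior of $E$.

We now use Pogorelov's method [P]. Maximize
$$\Phi=\log w+\log\psi_{ee}+|\nabla\psi|^2/(2\Lambda^2)$$
over $\{w>0\}$ and unit vectors $e$. At the maximum, rotate so that $D^2\psi$ is diagonal and $e=e_1$. Equation (11) reads $\log\det D^2\psi=x\cdot\nabla\psi-\psi-V$. Therefore
$$
\mathcal L\psi_k=-V_k,\qquad\mathcal L\psi_{11}=\sum_{i,j}\frac{\psi_{1ij}^2}{\psi_{ii}\psi_{jj}}+\psi_{11}-V_{11}.
$$
Also $|\nabla w|\le2\Lambda$ and $\mathcal Lw\ge-C\Lambda$. So the inequality $\mathcal L\Phi\le0$ gives
$$
0\ge\frac{\psi_{11}}{\Lambda^2}-\frac{C\Lambda}w-\frac{C\Lambda^2}{w^2\psi_{11}}+\sum_{i\ge2}\frac1{\psi_{ii}}\Big(\frac{\psi_{11i}^2}{\psi_{11}^2}-\frac{w_i^2}{w^2}\Big).
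$$
From $\nabla\Phi=0$ we get $\psi_{11i}/\psi_{11}=-w_i/w-\psi_i\psi_{ii}/\Lambda^2$. Hence each summand is at least $2w_i\psi_i/(w\Lambda^2)\ge-4/w$. It follows that $w\psi_{11}\lesssim\Lambda^3$ at the maximum. Comparing with the value of $\Phi$ at $x_0$ proves (c).

(d) Apply the divergence theorem on each facet. Two facets with unit normals $\nu,\nu'$ that meet in a ridge have outer conormals whose sum has length $|\nu-\nu'|$. The integral is therefore at most
$$r^{-1}\max_{rP}|\nabla\psi|\sum_{\text{ridges}}\mathcal H^{n-2}(\text{ridge})\,|\nu-\nu'|.$$
The sum is at most $2\pi$ times the $(n-2)$-nd intrinsic volume of $P$, which is $\lesssim1$. Now use (b). ∎

### 5.4. From the interior to the facets

By Lemma 6(a),(c), we have $\tau\asymp I$ on $\frac34P$. Let $B_0$ be the average of $B$ over $\frac34P$. The Poincaré inequality and (10) give
$$\int_{\frac34P}|B-B_0|\,dx\lesssim\gamma.\tag{12}$$
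For $x$ in a facet of $P$, let $y,f$ denote the corresponding $y_i,f_i$. For $\frac12\le r\le1-d_q$, the measure $dr\,d\mathcal H^{n-1}(x)$ is $\lesssim d\mu(rx)$. Moreover, $\|y\|^2\le3(1-r)$ at the point $rx$. In what follows, all fields and norms are evaluated at $rx$.

*The radial component.* Let $a(r,x)=y\cdot W(rx)/r$. By (7),
$$r^2\partial_ra=y\cdot(DW-B)\,rx+y\cdot R,$$
so $|\partial_ra|\lesssim\Gamma\sqrt{1-r}\,(1+\|x\|)$. Since $\|x\|^2=\partial_r^2[\psi(rx)]$, integration by parts and Lemma 6(b) give $\int_{1/2}^{1-d_q}(1-r)\|x\|^2dr\lesssim1$. By Cauchy–Schwarz,
$$\int_{\partial P}\int_{1/2}^{1-d_q}|\partial_ra|\lesssim\gamma .$$
By (7) and (12), $\int_{\partial P}|a-y\cdot B_0x|\lesssim\gamma$ for some $r\in[\frac12,\frac34]$.

In the layer $d_q\le1-r\le2d_q$, the function $\beta_i$ is bounded below over the $i$-th facet, uniformly in $q$. The layer has width $\Lambda_0/q$. So (10) gives $\int_{\partial P}|a-f|=o(1)$ for some $r$ in the layer. Consequently
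$$\int_{\partial P}|y\cdot B_0x-f|\lesssim\gamma+o(1).\tag{13}$$

*The tangential components.* Let $b_e(r,x)=y\cdot B(rx)e$. For $\frac12\le r\le1-q^{-1/2}$, Lemma 6(c) gives
$$|\partial_rb_e|\le\Gamma\,\|y\|\,\|x\|\,\|e\|\lesssim\Gamma\,\|e\|\log^{3/2}\tfrac2{1-r}.$$
By Lemma 6(d) and Cauchy–Schwarz,
$$
\int_{\partial P}\int_{1/2}^{1-q^{-1/2}}\sum_e|\partial_rb_e|\lesssim\gamma\Big(\int_{1/2}^1\log^4\tfrac2{1-r}\,dr\Big)^{1/2}\lesssim\gamma.
$$
We also have $|b_e|\le\|B\|\,\|y\|\,\|e\|$, so
$$
\Big(\int_{\partial P}\sum_e|b_e|\Big)^2\lesssim(1-r)\log\tfrac2{1-r}\int_{\partial P}\|B\|^2 .
$$
Now $\mathbb E\|B\|^2=O(1)$, whereas $\int^1dr\big/\big((1-r)\log\frac2{1-r}\big)$ diverges. So the left side is $o(1)$ for some $r\le1-q^{-1/2}$. Together with (12), this gives
$$\int_{\partial P}\sum_e|y\cdot B_0e|\lesssim\gamma+o(1).\tag{14}$$

Since $P$ is round, $x$ and the vectors $e$ form a uniformly well-conditioned basis. Also $y\cdot x=1$ and $y\cdot e=0$. So (13) and (14) give $\int_{\partial P}|B_0^{\mathsf T}y-fy|\lesssim\gamma$ for large $q$. This proves Proposition 4, with $t=t_q$ and $M=B_0^{\mathsf T}$. ∎

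## 6. Proof of Theorem 1(i)–(iii)

### Step 1. A single reference measure

Choose $t_0\in[\frac14,\frac34]$ by Proposition 4, and put $\omega=\omega_{t_0}$ and
$$p_1(t)=p(t_0)+(t-t_0)\,n\int f\,d\omega.$$
On $\operatorname{supp}\omega$ we have $h_{P_{t_0}}=g_{t_0}$. Hence every body $R\subset P_t$ with the origin in its interior satisfies $0\le\mathcal D(P_{t_0},R)\le p_1(t)-\mathcal P(R)$.

In particular, the affine function $p_1-p_0$ is nonnegative on $[0,1]$. It is at most $2\delta$ at $t_0$, so it is at most $8\delta$ on $[0,1]$. Thus
$$\mathcal D(P_{t_0},R)\le8\delta\qquad\text{for }R=K,\ R=L,\text{ and all }R=P_t.\tag{15}$$

From $|y_0|,|y_1|\le1$ we obtain the coordinatewise bound
$$|y_t(u)_k|\le\exp\big(-\min(t,1-t)\,|a_k-f(u)|\big).\tag{16}$$
If $u\in\operatorname{supp}\omega$, then $|y_{t_0}(u)_k|\ge c$ for some $k$. For this $k$, (16) gives $|a_k-f(u)|\lesssim1$. Therefore
$$\min_k|a_k-f|\lesssim1\quad\text{and}\quad|y_t|\asymp1\ \text{ for all }t\in[0,1],\qquad\text{on }\operatorname{supp}\omega.\tag{17}$$

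### Step 2. A basis adapted to both bodies

**Lemma 7.** *There are a basis $b_1,\dots,b_n$ and real numbers $f_1,\dots,f_n$ with the following properties. For $v=\sum v_ib_i$,*
$$h_K(v)\asymp\sum|v_i|,\qquad h_L(v)\asymp\sum|v_i|e^{f_i}.\tag{18}$$
*Moreover, if we write $y_0(u)=\sum\zeta_i(u)b_i$ and*
$$E(u)=\sum_i|\zeta_i(u)|\,\big|e^{f_i-f(u)}-1\big|,$$
*then $\int E\,d\omega\lesssim\sqrt\delta$.*

*Proof.* For directions $u_0,\dots,u_n$, write $f_i=f(u_i)$. Let $m_i^t$ be the determinant of $(y_t(u_j))_{j\ne i}$, with signs chosen so that $\sum m_i^t\,y_t(u_i)=0$. For any matrix $M$,
$$\sum_im_i^t(f_i-f_0)\,y_t(u_i)=\sum_im_i^t(f_i-M)\,y_t(u_i).$$
Take the determinant of each side with $y_t(u_2),\dots,y_t(u_n)$. By Proposition 4, every interval $I$ contains a $t$ such that
$$\int|m_0^tm_1^t|\,|f_0-f_1|\,d\omega_t^{\otimes(n+1)}\lesssim\sqrt\delta/|I|.\tag{19}$$

Roundness and Cauchy's projection formula give $\int|y_{t_0}\cdot v|\,d\omega\gtrsim|v|$ for all $v$. Iterating, $\int|m_0^{t_0}|\,d\omega^{\otimes n}\gtrsim1$. So the permutation-invariant set
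$$\mathcal G=\{(u_1,\dots,u_n):|m_0^{t_0}|\ge c\}$$
has measure $\gtrsim1$. The function $\log|m_0^t|$ is affine in $t$ and nonpositive. Hence $|m_0^t|\asymp1$ on $\mathcal G$ for all $t\in[0,1]$.

For a tuple in $\mathcal G$, the vectors $b_i=y_0(u_i)$ therefore satisfy (18). By Cramer's rule,
$$|\zeta_1(u_0)|\,e^{t(f_1-f_0)}\asymp|m_0^tm_1^t|.\tag{20}$$
By averaging over $\mathcal G$ and symmetry, it suffices to show that
$$E_1:=|\zeta_1(u_0)|\,|e^{f_1-f_0}-1|$$
has integral $\lesssim\sqrt\delta$ over $S^{n-1}\times\mathcal G$ with respect to $\omega^{\otimes(n+1)}$. On the region $|f_0-f_1|\le C$, this follows from (19) and (20) at $t=t_0$.

Let $N=N(n)$ be large. By (17), the remaining region is covered by at most $n^2$ sets of the form $\{\rho/2\le|f_0-f_1|\le2\rho\}$, where $\rho=|a_k-a_l|\ge4N$. Fix such a $\rho$. To treat $f_1<f_0$, choose $t\in[N/\rho,2N/\rho]$ satisfying (19). To treat $f_1>f_0$, choose it with $1-t\in[N/\rho,2N/\rho]$. In either case, (20) gives $E_1\lesssim|m_0^tm_1^t|$.

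It remains to pass from $\omega_t$ to $\omega$. Let $\hat y_j=y_t(u_j)/|y_t(u_j)|$, let $\hat m_i$ be the corresponding determinants, and put
$$
\kappa=\sum_{(k,l):\,|a_k-a_l|\ge\rho/4}(\hat y_0)_k^2\,(\hat y_1)_l^2,\qquad\Theta=|\hat m_0\hat m_1|\,\big(\kappa-\tfrac12\big)_+ .
$$
On the supports of both $\omega$ and $\omega_t$ we have $|y_t|\asymp1$. By (16) and the choice of $N$, at least $7/8$ of the squared length of $\hat y_j$ lies in coordinates $k$ with $|a_k-f_j|\le\rho/16$. Consequently $\kappa\ge3/4$ if $|f_0-f_1|\ge\rho/2$, and $\kappa\le1/4$ if $|f_0-f_1|<\rho/8$. On these supports, therefore,
$$|m_0^tm_1^t|\,\mathbf 1_{\{|f_0-f_1|\ge\rho/2\}}\lesssim\Theta\lesssim|m_0^tm_1^t|\,|f_0-f_1|/\rho .$$
By (19), $\int\Theta\,d\omega_t^{\otimes(n+1)}\lesssim\sqrt\delta$. The function $\Theta$ is bounded and $C$-Lipschitz in each $\hat y_j$. Apply Lemma 3 and (15) to one variable at a time, in the coordinates in which $P_t$ is round. This gives $\int\Theta\,d\omega^{\otimes(n+1)}\lesssim\sqrt\delta$, as required. ∎

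### Step 3. Volume estimates

Let $R\in\{K,L\}$, and let $R'$ be a convex body with $R\subset R'\subset CR$. In the coordinates in which $R$ is round, $h_{R'}/h_R$ is bounded and $C$-Lipschitz. Minkowski's inequality states that $(|R'|/|R|)^{1/n}\le\int(h_{R'}/h_R)\,d\bar V_R$. Together with Lemma 3 and (15), it gives
$$\frac{|R'|}{|R|}-1\lesssim\sqrt\delta+\int\Big(\frac{h_{R'}}{h_R}-1\Big)d\omega .\tag{21}$$

*Proof of (i).* Define $T$ by $T^{\mathsf T}b_i=e^{f_i}b_i$, and let $K'=\operatorname{conv}(K\cup T^{-1}L)$. By (18), $K'\subset CK$ and $TK'\subset CL$. For $v=y_0(u)$ and $f=f(u)$, we have $h_K(v)=h_L(e^{-f}v)=1$. By (18) again,
$$|h_L(T^{-\mathsf T}v)-h_L(e^{-f}v)|+|h_K(e^{-f}T^{\mathsf T}v)-h_K(v)|\lesssim E(u).$$
Hence $h_{K'}/h_K$ and $h_{TK'}/h_L$ are both at most $1+CE$. Lemma 7 and (21) prove (i).

*Splitting $K$.* Let $0<\eta\le1$. Sort the $f_i$ and divide them into clusters by cutting at every gap of length at least $\eta$. Each cluster has diameter at most $n\eta$. Let $\pi_j$ be the corresponding spectral projections of $T$, and put
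$$Z_j=\pi_jK',\qquad Z=\bigoplus_jZ_j .$$
Then $K'\subset Z\subset CK$ and $h_Z(v)=\sum_jh_{K'}(\pi_j^{\mathsf T}v)$.

Given $u$, choose the cluster containing the $f_i$ nearest to $f(u)$. Every $f_i$ outside that cluster is at distance at least $\eta/2$ from $f(u)$. So the corresponding coefficients satisfy $|\zeta_i(u)|\lesssim E(u)/\eta$. It follows that $h_Z/h_K\le1+CE/\eta$, and (21) yields
$$|Z|\le(1+C\sqrt\delta/\eta)\,|K|.\tag{22}$$

*Proof of (ii).* Take $\eta=\delta^{1/4}$, and let $\bar f_j$ be a member of the $j$-th cluster. The basis $(b_i)$ is well conditioned, and each $Z_j$ is round in its span. Hence $TZ_j\subset\theta_jZ_j$ with $\theta_j=(1+C\eta)e^{\bar f_j}$. Thus $L\subset\bigoplus\theta_jZ_j$. By (22) and (i),
$$\Big|\bigoplus\theta_jZ_j\Big|\le(1+C\eta)\det T\,|Z|\le(1+C'\eta)|L|.$$
By (22), the centroid of each $Z_j$ is within $C\eta$ of the origin. Recenter each $Z_j$ and dilate it by $1+C\eta$, so that it contains the old one. This produces the required equality pair.

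*Proof of (iii).* Let $\eta$ be the minimum of $1$ and the largest gap between consecutive $f_i$. If $\eta<1$, then $T$ is a scalar multiple of $I+O(\eta)$. So (i) gives $\alpha(K,L)\lesssim\sqrt\delta+\eta$, and this bound is trivial when $\eta=1$. If $\eta>0$, there are at least two clusters, and (22) gives $\operatorname{dec}(K)\lesssim\sqrt\delta/\eta$. Since always $\operatorname{dec}(K)\lesssim1$, (iii) follows. ∎

## 7. Sharpness of the exponents

Throughout this section $\eta\to0$.

**Parts (i) and (iii).** Let $K=\mathbb B$ and $h_L=1+\eta Y$, where $Y\ne0$ is a spherical harmonic of degree four. The deficit is $O(\eta^2)$. To first order, the support functions of ellipsoids near $\mathbb B$ involve only degrees at most two. So $L$ is at volume distance $\gtrsim\eta$ from every ellipsoid. Also $\operatorname{dec}(\mathbb B)>0$. Thus the exponent $1/2$ is optimal in both parts.

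**Part (ii), $n\ge3$.** Let $Y\ne0$ be a spherical harmonic of degree three on $S^{n-2}$, and put
$$Q_a=\{(x,z)\in\mathbb R^{n-1}\times[-1,1]:\ x\cdot\theta\le e^a+\eta zY(\theta)\text{ for all }\theta\in S^{n-2}\}.$$
These bodies are origin-symmetric. For small $\eta$ and $a$, the function $e^a+\eta zY$ is the support function of the slice at height $z$. Hence $|Q_a|=e^{(n-1)a}v(\eta e^{-a})$, where $v$ is an even polynomial with $v(0)>0$.

Take $K=Q_0$ and $L=Q_\eta$. Then $K_{1/2}\subset Q_{\eta/2}$, and $\partial_a^2\log|Q_a|=O(\eta^2)$. So the deficit is $O(\eta^4)$.

Suppose that equality pairs $(K^*,L^*)$ contained $(K,L)$ with volume excess $o(\eta)$.

- If $L^*=\theta K^*$, comparing volumes gives $\theta=1+\frac{n-1}n\eta+o(\eta)$. Then $K^*$ contains both $\theta^{-1}L$ and the part of $K$ with $|z|>1/\theta$. This forces an excess $\gtrsim\eta$, a contradiction.
- Otherwise $K^*$ is a nontrivial direct sum converging to the circular cylinder, whose only decomposition is into its ball and its segment. So $K^*$ is a cylinder with nearly vertical axis and nearly horizontal bases. Its slices at heights $|z|\le\frac12$ are translates of one another. But $Y$ is orthogonal to the linear functions. So for $\frac14\le z\le\frac12$, the slices of $K$ at heights $\pm z$ remain at volume distance $\gtrsim\eta$ after any translation. Again the excess is $\gtrsim\eta$, a contradiction.

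**Part (ii), $n=2$.** Let $K,L$ be the centered translates of the trapezoids $\{|z|\le1,\ |x|\le e^a+\eta z\}$ for $a=0$ and $a=\eta$. With $s=\eta e^{-a}$, the normalized cone volumes of the horizontal sides are $\frac14(1\pm s)(1\mp s/3)$. Each slanted side has normalized cone volume $\frac14+\frac{s^2}{12}$.

On the horizontal sides, both $f$ and $\bar V_K-\bar V_L$ are $O(\eta^2)$. On the slanted sides they are $O(\eta)$ and $O(\eta^3)$ respectively. The two logarithmic Minkowski deficits therefore sum to $O(\eta^4)$.

Homothetic pairs have excess $\gtrsim\eta$ as before. In every other equality pair, $K^*$ is an origin-symmetric parallelogram. It contains $K\cup-K$, which again gives excess $\gtrsim\eta$.

This completes the proof of Theorem 1. ∎

## 8. Proof of Theorem 2

Let $S$ be the centered homothet of $(1-\lambda)K+\lambda L$ with volume one. Write $\langle\cdot\rangle$ for the mean with respect to $\bar V_S$, and put $a=h_K/h_S$ and $b=h_L/h_S$. Mixed volumes are translation invariant, so
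$$\rho:=|(1-\lambda)K+\lambda L|^{1/n}=(1-\lambda)\langle a\rangle+\lambda\langle b\rangle .$$
By (1), $\langle\log a\rangle\ge0$ and $\langle\log b\rangle\ge0$. Let $J(s)=s-\log(1+s)$. This function is convex, nonnegative, and increasing for $s\ge0$. By Jensen's inequality,
$$
\rho-1\ge(1-\lambda)\langle J(a-1)\rangle+\lambda\langle J(b-1)\rangle\ge2\min(\lambda,1-\lambda)\,J\Big(\tfrac12\big\langle(a-1)_++(b-1)_+\big\rangle\Big).
$$
Put $\alpha=|K\triangle L|\le2$. Minkowski's inequality for $S$ and $\operatorname{conv}(K\cup L)$ gives
$$
\big\langle(a-1)_++(b-1)_+\big\rangle\ge\langle\max(a,b)\rangle-1\ge\Big(1+\frac\alpha2\Big)^{1/n}-1\ge\frac\alpha{3n}.
$$
Since $J(s)\ge s^2/3$ on $[0,\frac13]$, the stated inequality follows.

For optimality, let $K$ be the centered unit cube. Obtain $L$ by multiplying $\lfloor n/2\rfloor$ side lengths by $e^{1/n}$ and as many others by $e^{-1/n}$. Then $|K\triangle(L+x)|\ge2(1-e^{-1/3})$ for every $x$, whereas $|\frac12(K+L)|^{1/n}\le\cosh\frac1{2n}\le1+n^{-2}$. ∎
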